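\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{Lem}{Lemma}
\newtheorem{Thm}{Theorem}
\newtheorem{Def}{Definition}
\newcommand{\ecc}{\operatorname{ecc}}
\newcommand{\far}{\operatorname{far}}

\title{Tight Bounds for Computing the Diameter of Planar Networks\\ in the CONGEST Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an unweighted planar network with $n$ nodes and diameter $D$, we determine up to logarithmic factors the number of CONGEST rounds needed to compute $D$ exactly. It is $\tilde\Theta(\min\{D^2,n\})$. Our algorithm is deterministic and computes all eccentricities, and our lower bound holds for randomized algorithms. For $K_h$-minor-free networks we show that the dependence on the diameter is $D^{\Theta(h)}$. To our knowledge, there was previously no $\tilde O(D^2)$-round algorithm and no lower bound above $\Omega(D)$ for planar networks, and no $\operatorname{poly}(D,\log n)$-round algorithm for minor-free networks.
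\end{abstract}

\section{Introduction}\label{sec:intro}
Computing the diameter of a network is one of the basic problems of distributed graph algorithms. In the \emph{CONGEST} model the network is an $n$-vertex graph $G$, and in each round every vertex may send $O(\log n)$ bits to each neighbor. A global problem takes $\Omega(D)$ rounds, where $D$ is the diameter, and one would like to come close to this bound. For the diameter of general graphs this is impossible. It can be computed in $O(n)$ rounds~\cite{HW12,PRT12}, but Frischknecht, Holzer and Wattenhofer~\cite{FHW12} showed that $\Omega(n/\log n)$ rounds are needed even when $D$ is constant. Abboud, Censor-Hillel and Khoury~\cite{ACK16} proved a near-linear bound for sparse graphs as well.

This paper is about planar networks and, more generally, networks that exclude a fixed minor. Here many global problems become easy. A planar embedding, a minimum spanning tree and a depth-first search tree can all be found in $\tilde O(D)$ rounds~\cite{GH16a,GH16b,GP17}, and the underlying communication tools extend to minor-free networks~\cite{GH21}. See~\cite{Sen26} for recent work on shortest paths and flows.

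The diameter has been harder. Li and Parter~\cite{LP19} gave the first algorithm for planar networks whose round complexity is polynomial in $D$ and $\log n$. It is randomized and takes $\tilde O(D^5)$ rounds. It rests on the fact that the vertices of a planar graph have only $O(k^3)$ distance patterns with respect to a face of length $k$. Fredslund-Hansen, Mozes and Weimann~\cite{FMW26} recently lowered this count to the optimal $O(k^2)$. Substituting the new count, which is smaller by a factor of about $D$, gave them the fastest distributed algorithm to date.

In the sequential setting, truly subquadratic diameter algorithms are known both for planar graphs~\cite{Cab19,FMW26,ZP26} and for minor-free graphs~\cite{DHV22,LW24}. We know of no such extension of the distributed algorithm. It relies on separators of size $\tilde O(D)$, and these do not exist even in a grid with one universal vertex added.

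Thus the round complexity of the diameter in planar networks has remained open. As far as we know, even an $\tilde O(D)$-round algorithm had not been ruled out.

\paragraph{Our results and techniques.}
We settle the planar problem up to logarithmic factors.

\begin{Thm}\label{thm:upper}
There is a deterministic CONGEST algorithm that, in an unweighted $n$-vertex planar network of diameter $D$, lets every vertex learn its eccentricity and the diameter in $O(D^2\log n)$ rounds.
\end{Thm}

\begin{Thm}\label{thm:lower}
There is a constant $c$ such that the following holds whenever $c\le D\le n/c$. Every CONGEST algorithm that computes, with probability at least $2/3$, the diameter of unweighted $n$-vertex planar networks whose diameter lies in $[D-2,D]$ takes $\Omega(\min\{D^2,n\}/\log n)$ rounds.
\end{Thm}

With the $O(n)$-round algorithm for general graphs, these theorems give $\tilde\Theta(\min\{D^2,n\})$. In particular, planar networks of diameter $\sqrt n$ are already almost as hard as arbitrary networks. For minor-free networks we determine the exponent of $D$ up to a constant factor.

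\begin{Thm}\label{thm:minor}
Fix $h\ge5$ and consider unweighted $n$-vertex $K_h$-minor-free networks of diameter at most $D$.
\begin{enumerate}
\item[(a)] All eccentricities can be computed with high probability in $D^{3h}\log^{O(h)}n$ rounds.
\item[(b)] There is a constant $c_h$ such that, for $c_h\le D\le n^{1/(h-2)}$, computing the diameter with probability at least $2/3$ takes $\Omega(D^{h-3}/\log n)$ rounds.
\end{enumerate}
\end{Thm}

The main idea comes from the distance oracle of Fredslund-Hansen, Mozes and Wulff-Nilsen~\cite{FMWN20}. The \emph{pattern} of a vertex is its vector of distances to the boundary of a region, taken up to an additive constant. They treat a pattern as an object in its own right. It has a distance to every vertex beyond the boundary, and it \emph{induces} a pattern on the next boundary in a hierarchy of regions. Their oracle follows one pattern down such a hierarchy in order to answer a query.

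We move all patterns of a region up a hierarchy at once. One vertex, the leader of the region, holds the set of patterns. Since patterns induce patterns, the leader can compute this set from the sets held by the leaders of the child regions, without hearing from the vertices that realize them. Each set has $O(D^2)$ elements~\cite{FMW26} and can be written with $O(1)$ words per element~\cite{MWW22}. It is sent only once, by pipelining along one path. A second pass goes down the hierarchy and tells each pattern how far it is from the farthest vertex outside its region. For this to work, every region must have diameter $O(D)$ and its whole boundary must lie on a \emph{single} face of length $O(D)$. We obtain such regions by cutting the Euler tour of a breadth-first search (BFS) tree. They take the place of the bounded diameter decomposition of~\cite{LP19}.

The lower bound shows that sending the patterns cannot be avoided. A triangular grid has $\Theta(D^2)$ patterns with respect to its three corners alone. When two such grids are joined at their corners, each pattern is at maximum distance from at most one pattern on the other side. This puts a set disjointness instance of size $\Theta(D^2)$ across a cut of three edges.

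In minor-free networks we replace separators by a random hierarchy of clusters with small sets of landmarks. For each fixed vertex, with constant probability, the landmarks meet all shortest paths from that vertex. Patterns with respect to the landmarks then determine its eccentricity.

\section{Preliminaries}\label{sec:prelim}
Graphs are undirected and unweighted. The network $G=(V,E)$ is connected and has $n\ge2$ vertices and $m$ edges. We write $d_H(u,v)$ for distance in a graph $H$, and $\ecc(u)=\max_v d_G(u,v)$. Logarithms are binary, and $\tilde O$ hides factors polylogarithmic in $n$. In statements about $K_h$-minor-free graphs, constants may depend on $h$.

\paragraph{The model.}
A \emph{word} has $O(\log n)$ bits. Each vertex has a distinct one-word identifier. By pipelining, $x$ words can be sent along a path of length $\ell$, or broadcast in a tree of depth $\ell$, in $O(x+\ell)$ rounds. In $O(D)$ rounds the vertices can build a BFS tree and learn $n$ and a number between $D$ and $2D$. Our algorithms use this number wherever a parameter or a schedule refers to $D$. Once the eccentricities are known, the diameter takes $O(D)$ more rounds.

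Our lower bounds use the standard simulation argument~\cite{FHW12}, combined with the linear lower bound on the randomized communication complexity of set disjointness~\cite{KS92}.

\begin{Lem}[Two-party simulation]\label{lem:sim}
Let $G_{X,Y}$, for $X,Y\subseteq U$, be networks on a fixed set of $n$ vertices partitioned into $V_A$ and $V_B$. Suppose that the edges inside $V_A$ depend only on $X$, the edges inside $V_B$ depend only on $Y$, and the sides are joined by a fixed set of $s$ edges. If the diameter of $G_{X,Y}$ determines whether $X\cap Y=\emptyset$, then computing it with probability at least $2/3$ takes $\Omega(|U|/(s\log n))$ rounds.
\end{Lem}

\paragraph{Embeddings and tours.}
The planar algorithm starts by computing an embedding.

\begin{Lem}[Distributed embedding~\cite{GH16a}]\label{lem:embed}
In a planar network, a deterministic $O(D\log n)$-round algorithm gives each vertex the clockwise order of its edges in one planar embedding.
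\end{Lem}

Let $T$ be a BFS tree of the embedded graph $G$. Each edge $xy$ has two \emph{darts}, $(x,y)$ with tail $x$ and $(y,x)$ with tail $y$. The \emph{tour} walks once around $T$, starting at the root, and numbers the darts $1,\dots,2m$. A non-tree dart $(x,y)$ is followed by its clockwise successor at $x$. A tree dart $(x,y)$ is followed by the clockwise successor of $(y,x)$ at $y$.

Let $x_{i-1}$ be the tail of dart $i$, and let $x_{2m}=x_0$. Then $x_0,\dots,x_{2m}$ is a closed walk in $T$ that pauses at non-tree darts and crosses every tree edge once in each direction. The two darts of a non-tree edge are \emph{partners}. The non-tree edges are drawn without crossings in the only face of $T$, so no two pairs of partners interleave in the tour.

The darts whose tails lie in the subtree of a vertex are consecutive. Hence, by summing degrees over subtrees, every vertex learns the numbers of its darts and of their partners in $O(D)$ rounds.

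\paragraph{Random partitions.}
For minor-free networks we use clustering by exponentially distributed start times.

\begin{Lem}[Low diameter partition~\cite{MPX13,MPVX15}]\label{lem:mpx}
Let $H$ be a graph on at most $n$ vertices and let $n^{-O(1)}\le\gamma<1$. In $O(\gamma^{-1}\log n)$ rounds, using only edges of $H$, one can compute a random partition of $V(H)$ with the following properties. With high probability, every part comes with a rooted spanning tree of depth $O(\gamma^{-1}\log n)$. Any fixed ball of $H$ of radius $r\ge1$ lies in a single part with probability $1-O(\gamma r)$.
\end{Lem}

\section{Patterns}\label{sec:patterns}
Definitions~\ref{def:pattern} and~\ref{def:p2v} and Lemma~\ref{lem:dist} are adapted from~\cite{FMWN20}. We state them for subgraphs that may have been cut open along their boundary.

\begin{Def}[Pattern]\label{def:pattern}
Let $\beta=(b_0,\dots,b_k)$ be a sequence of vertices of a connected graph $H$. The \emph{pattern} of a vertex $u$ with respect to $\beta$ in $H$ is the vector $p$ with $p[i]=d_H(u,b_i)-d_H(u,b_{i-1})$ for $1\le i\le k$. The \emph{offset} of $u$ is $o(u)=d_H(u,b_0)$. We write $p(b_i)=\sum_{j\le i}p[j]$, so that $d_H(u,b_i)=o(u)+p(b_i)$.
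\end{Def}

\begin{Def}[Piece]\label{def:piece}
A \emph{piece} of a connected graph $F$ is a connected graph $H$, a nonempty sequence $\partial H$ of \emph{boundary} vertices of $H$, and a map $\varphi:V(H)\to V(F)$ that takes edges to edges. For every non-boundary vertex $x$ we require that $x$ is the only preimage of $\varphi(x)$, and that every edge at $\varphi(x)$ is the image of an edge at $x$. Such a vertex $\varphi(x)$ is called \emph{interior} to the piece.
\end{Def}

We usually leave $\varphi$ implicit. Patterns and offsets in a piece are taken with respect to $\partial H$ in $H$. A path of $F$ that starts at an interior vertex \emph{lifts} to $H$ up to and including its first non-interior vertex, and that vertex lifts to a boundary vertex.

\begin{Def}[Distance from a pattern, induced pattern]\label{def:p2v}
Let $p$ be a pattern of a piece $H$ of $F$. For $v\in V(F)$ let
\[ d_F(p,v)=\min_{b\in\partial H}\{p(b)+d_F(b,v)\}. \]
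The pattern \emph{induced} by $p$ on a sequence $c_0,\dots,c_j$ of vertices of $F$ has entries $d_F(p,c_i)-d_F(p,c_{i-1})$.
\end{Def}

\begin{Lem}\label{lem:dist}
Let $H$ be a piece of $F$ and let $u\in V(H)$ have pattern $p$. If $v\in V(F)$ is not interior to $H$, then $d_F(u,v)=o(u)+d_F(p,v)$. Hence, with respect to a sequence $c_0,\dots,c_j$ of non-interior vertices, the pattern of $u$ in $F$ is the one induced by $p$, and its offset is $o(u)+d_F(p,c_0)$.
\end{Lem}
\begin{proof}
We have $o(u)+d_F(p,v)=\min_b\{d_H(u,b)+d_F(b,v)\}$, and every term is at least $d_F(u,v)$. If $u$ is a boundary vertex, then $b=u$ gives equality. Otherwise, lift a shortest path from $u$ to $v$ up to its first non-interior vertex. The end $b$ of the lifted path gives equality.
\end{proof}

\paragraph{Bounding the number of patterns.}
Part (a) of the next lemma is due to Fredslund-Hansen, Mozes and Weimann~\cite{FMW26}. Part (b), and its use for compression, are due to Mozes, Wallheimer and Weimann~\cite{MWW22}. We include a proof for completeness. Property $(*)$ in the proof is the weak separation of Leclerc and Zelevinsky~\cite{LZ98}.

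\begin{Lem}[Patterns on a face]\label{lem:face}
Let $H$ be a connected plane graph, and let $\beta$ be a subsequence of a facial walk of length $k$. Then (a) there are $O(k^2)$ distinct patterns with respect to $\beta$, and (b) the patterns of two adjacent vertices differ in at most four entries.
\end{Lem}
\begin{proof}
First let $H$ be bipartite and let $\beta=(b_0,\dots,b_k)$ be the whole closed walk, so $b_k=b_0$. Every pattern then lies in $\{-1,1\}^k$ and has sum zero. Let $u$ and $v$ have patterns $p$ and $q$. We claim:
\begin{center}
$(*)$\quad there are no $i_1<i_2<i_3<i_4$ at which $p-q$ has signs $+,-,+,-$.
\end{center}
Suppose there are, and let $g(x)=d_H(u,x)-d_H(v,x)$. The entries of $p-q$ are the increments of $g$ along $\beta$. Removing the four steps $i_1,\dots,i_4$ cuts the closed walk into four arcs. Choose a maximizer of $g$ on each of the arcs that follow $i_1$ and $i_3$, and a minimizer on each of the other two. Each maximum exceeds each minimum, as the step between their arcs shows.

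Let $\theta$ be the larger of the two minima. The function $g$ does not increase along a shortest path towards $u$, and does not decrease along a shortest path towards $v$. So both $\{g\le\theta\}$ and $\{g>\theta\}$ induce connected subgraphs. This gives two disjoint paths whose ends alternate around a face, which contradicts planarity and proves $(*)$.

Call a prefix of a pattern \emph{branching} if both of its one-entry extensions are prefixes of patterns. Suppose that two distinct branching prefixes $y,z$ have the same length and sum. We may assume that the first nonzero entry of $y-z$ is positive, and then a later entry is negative. Extend $(y,1)$ to a pattern $p$ and $(z,-1)$ to a pattern $q$. The next entry of $p-q$ is positive. Since $p-q$ has sum zero, a still later entry is negative, contradicting $(*)$. Hence there are at most $i+1$ branching prefixes of length $i$, and the binary trie of the patterns has at most $1+k(k+1)/2$ leaves.

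If $u$ and $v$ are adjacent, then $g$ takes only the values $\pm1$. The nonzero entries of $p-q$ therefore alternate in sign and are even in number. By $(*)$, applied to $p-q$ and to $q-p$, there are at most two.

In the general case, subdivide every edge once. Each entry of an original pattern is half the sum of a block of entries of the new pattern, and these blocks are disjoint. Adjacent vertices are now at distance two. Both claims follow.
\end{proof}

Le and Wulff-Nilsen~\cite{LW24} proved the following for any vertex set $S$ of a $K_h$-minor-free graph and any $s_0\in S$. The sets $\{(s,i)\in S\times\mathbb Z: i\le d(u,s)-d(u,s_0)\}$, one for each vertex $u$, form a system of VC-dimension at most $h-1$. When the diameter is at most $D$, only $|i|\le D$ matters, so the Sauer--Shelah lemma gives the next bound.

\begin{Lem}[Patterns in minor-free graphs~\cite{LW24}]\label{lem:lw}
A $K_h$-minor-free graph of diameter at most $D$ has $O((wD)^{h-1})$ distinct patterns with respect to any sequence of $w$ vertices.
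\end{Lem}

\section{$O(D^2\log n)$ round algorithm for planar networks}\label{sec:upper}
We now prove Theorem~\ref{thm:upper}. Fix an embedding, a BFS tree $T$ and its tour. An \emph{interval} $(a,b]$ is a nonempty set of darts $\{a+1,\dots,b\}$.

\begin{Def}[Region]
A \emph{region} consists of one interval or of two disjoint intervals, and contains the partner of each of its non-tree darts. If there are two intervals, some non-tree edge must have a dart in each.
\end{Def}

\paragraph{The hierarchy.}
The root region is $(0,2m]$. A region is a leaf if each of its intervals is a single dart. Any other region is split as follows, in a way that resembles Jacobson's treatment of balanced parentheses~\cite{Jac89}.

Halve each interval that has at least two darts. This gives at most four \emph{blocks}. Call a non-tree dart \emph{long} if its partner lies in another block. Among the long darts of a block $B$, those with partners in a given block $B'$ are consecutive. Indeed, a dart between two of them has its partner either between the two or between their partners, and so in $B\cup B'$.

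The long darts of $B$ thus form consecutive groups. Cut $B$ just before the first dart of every group except the first group. Let $B[B']$ be the resulting interval that contains the group for $B'$. Two partners inside $B$ cannot enclose a long dart, so they are not separated by a cut.

The children are the regions with intervals $B[B']$ and $B'[B]$, one for each pair of blocks joined by a non-tree edge, together with the blocks that have no long dart. There are at most six children, and their intervals partition the intervals of the parent. The depth of the hierarchy is at most $\lceil\log 2m\rceil$.

\paragraph{The graph of a region.}
For $I=(a,b]$, let $T_I$ be the subtree of $T$ traced by $x_a,\dots,x_b$, and let $\partial I$ be the path of $T$ from $x_a$ to $x_b$.

The graph $H_R$ of a region $R$ consists of \emph{disjoint} copies of the trees $T_I$ of its intervals, together with the non-tree edges whose darts lie in $R$. Each such dart is attached to the copy of its tail in the tree of its own interval. The boundary $\partial R$ lists the vertices of the paths $\partial I$ in order. The graph of the root is $G$, with boundary $(x_0)$. The graph of a leaf is one edge with both ends on the boundary.

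If $Q$ is an ancestor of $R$, then each interval of $R$ lies in an interval of $Q$. This defines a map from $H_R$ to $H_Q$. The graphs of the children of a region cover all vertices and edges of its graph.

\begin{Lem}\label{lem:region}
For every region $R$, the graph $H_R$ is connected and has diameter at most $4D+1$, and $|\partial R|\le4D+2$. It is a piece of the graph of every ancestor, and in particular of $G$. A vertex interior to $R$ is interior to the parent of $R$ and has no copy in the graph of any sibling of $R$.
\end{Lem}
\begin{proof}
A subtree of $T$ has diameter at most $2D$, and if $H_R$ has two trees then an edge joins them. This proves the first sentence.

Let $I=(a,b]$ and $x\in V(T_I)$. We claim that $x\notin\partial I$ if and only if every $i$ with $x_i=x$ satisfies $a<i<b$. The part of the tour outside $I$ is a walk in $T$ from $x_b$ to $x_a$, so it visits all of $\partial I$. Suppose it also visits a vertex $x$ of $T_I$ that is not on $\partial I$. Then both parts of the tour cross the first edge from $x$ towards $\partial I$ twice. The tour crosses that edge only twice in total, so the claim holds.

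Thus a vertex $x\in V(T_I)\setminus\partial I$ is not in the tree of any interval disjoint from $I$, and is not on the boundary path of any interval containing $I$. Moreover, all darts with tail $x$ lie in $I$, so all edges of $G$ at $x$ appear in $H_R$. The remaining statements follow.
\end{proof}

Let $P_R$ be the set of patterns of the vertices of $H_R$, taken with respect to $\partial R$ in $H_R$.

\begin{Lem}\label{lem:code}
The set $P_R$ has $O(D^2)$ elements. From $P_R$ alone one can compute, in polynomial time, an encoding of it in $O(D^2)$ words.
\end{Lem}
\begin{proof}
We first place $\partial R$ on a short face. Give $T_I$, for $I=(a,b]$, the embedding inherited from $T$. The edges that $I$ crosses only once are exactly those of $\partial I$. So the tour around $T_I$ follows the tree darts of $I$ and then returns along $\partial I$.

Suppose $R$ has intervals $I=(a,b]$ and $J=(c,e]$, with $b\le c$. Join the copy of $x_b$ in $T_I$ to the copy of $x_c$ in $T_J$ by a new path $L$ of length $4D+1$, attached at the corners where $I$ ends and $J$ begins. We obtain a plane tree. Its tour follows $I$, $L$ and $J$, and then returns along the path $\Pi$ formed by $\partial I$, $L$ and $\partial J$. If $R$ has one interval, use the tree $T_I$ and $\Pi=\partial I$.

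The non-tree darts of $R$ attach during the outward part of this tour, in their original order. Add another path $L'$ of length $4D+1$ from the beginning of the outward part to its end. Among $L'$ and the non-tree edges, no two have interleaving ends, so all can be drawn in the face of the tree without crossings. Nothing attaches during the return trip. Hence $\Pi$ and $L'$ bound a face of length at most $12D+2$, and $\partial R$ is a subsequence of its walk.

By Lemma~\ref{lem:region}, the added paths change no distance between vertices of $H_R$. So Lemma~\ref{lem:face}(a) gives $|P_R|=O(D^2)$.

Now join two patterns of $P_R$ if they differ in at most four entries. Since $H_R$ is connected, Lemma~\ref{lem:face}(b) shows that the resulting graph is connected. Take a rooted spanning tree of it. Write out the root pattern, and for every other pattern write the index of its parent and the changed entries.
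\end{proof}

\paragraph{Preprocessing.}
We compute the embedding by Lemma~\ref{lem:embed} and number the darts. Let $G_R$ be the image of $H_R$ in $G$, which consists of the edges with a dart in $R$. It is connected and has diameter $O(D)$. Regions of equal depth are disjoint sets of darts, so each edge lies in at most two of their graphs. All regions of one depth can therefore communicate in parallel with constant slowdown.

The \emph{leader} of $R$ is the tail of its first dart. Suppose that the ends of every edge know the regions of the current depth that contain its darts. Each leader builds a BFS tree of $G_R$. For each ordered pair of blocks $B,B'$, it finds the first dart of $B$ with its partner in $B'$ by computing a minimum over this tree. These at most twelve values determine the children, and the leader broadcasts them. Each depth takes $O(D)$ rounds.

The leaders of the children of $R$ are vertices of $G_R$. They exchange messages with the leader of $R$ along its BFS tree.

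\paragraph{Upward pass.}
The leader of each region $R$ computes the following and sends it to the leader of the parent:
\begin{enumerate}
\item the sequence $\partial R$, with each vertex named by its interval and its identifier;
\item the distances in $H_R$ between all vertices of $\partial R$;
\item the set $P_R$ and, for each $p\in P_R$, the largest offset $\mu_R(p)$ of a vertex with pattern $p$.
\end{enumerate}
For a leaf this is immediate. Otherwise let $S_R\subseteq V(H_R)$ be the union of the images of the boundaries of the children. By Lemma~\ref{lem:region}, $S_R$ is exactly the set of vertices of $H_R$ that are interior to no child, and it contains $\partial R$.

For item 1, the path $\partial I$ is obtained by concatenating the boundary paths of the subintervals of $I$ and deleting backtracks.

For item 2, take a path of $H_R$ between vertices of $S_R$ and cut it at every vertex of $S_R$. Each resulting subpath lifts to a path between boundary vertices of one child. So the leader obtains $d_{H_R}$ on all of $S_R$ by a shortest path computation in the union of the children's distance tables.

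For item 3, let $b_0$ be the first vertex of $\partial R$. For a child $R'$ and $p\in P_{R'}$, the leader can now evaluate $d_{H_R}(p,b)$ for all $b\in\partial R$. This gives the pattern $p^\uparrow$ that $p$ induces on $\partial R$. By Lemma~\ref{lem:dist}, $P_R$ is the set of all these induced patterns, and
\[ \mu_R(q)=\max\{\mu_{R'}(p)+d_{H_R}(p,b_0)\;:\;R'\text{ a child of }R,\ p\in P_{R'},\ p^\uparrow=q\}. \]

\paragraph{Downward pass.}
The leader of each region $R$ receives the following from the leader of the parent:
\begin{enumerate}
\item[4.] the distances in $G$ between all vertices of $\partial R$;
\item[5.] for each $p\in P_R$, the value $\far_R(p)=\max\{d_G(p,v): v\in V\text{ is not interior to }R\}$.
\end{enumerate}
At the root, $x_0$ is the only non-interior vertex, and both items consist of a single zero. We show how the leader of $R$ computes them for a child $R'$.

For $x,y\in S_R$ we have
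\[ d_G(x,y)=\min\Big\{d_{H_R}(x,y),\ \min_{b,b'\in\partial R}\big(d_{H_R}(x,b)+d_G(b,b')+d_{H_R}(b',y)\big)\Big\}. \]
Indeed, each term is the length of a walk in $G$. Conversely, a shortest path in $G$ lifts entirely if all its vertices are interior to $R$, and otherwise it lifts from each end up to a vertex of $\partial R$. This gives item 4. It also lets the leader evaluate $d_G(p,x)$ for all $p\in P_{R'}$ and $x\in S_R$.

\begin{Lem}\label{lem:far}
For $p\in P_{R'}$, the value $\far_{R'}(p)$ is the largest of the following:
\begin{enumerate}
\item[(i)] $d_{H_R}(p,b_0)+\far_R(p^\uparrow)$;
\item[(ii)] $d_G(p,b)$, for $b\in\partial R'$;
\item[(iii)] $\mu_{R''}(q)+\min_{b\in\partial R''}\{q(b)+d_G(p,b)\}$, for a sibling $R''$ of $R'$ and $q\in P_{R''}$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $u\in V(H_{R'})$ have pattern $p$ and offset $o(u)$. By Lemma~\ref{lem:dist}, $\far_{R'}(p)$ is the maximum of $d_G(u,v)-o(u)$ over all $v$ not interior to $R'$. By Lemma~\ref{lem:region}, these $v$ are exactly the vertices that are not interior to $R$, or lie on $\partial R'$, or have a copy in the graph of a sibling.

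In $H_R$, the vertex $u$ has pattern $p^\uparrow$ and offset $o(u)+d_{H_R}(p,b_0)$. So Lemma~\ref{lem:dist} shows that the maximum over vertices of the first kind is (i). Vertices of the second kind give (ii).

For the third kind, let $v\in V(H_{R''})$ have pattern $q$ and offset $o(v)$. The vertex $u$ is not interior to $R''$, and no vertex of $\partial R''$ is interior to $R'$. Two applications of Lemma~\ref{lem:dist} give
\[ d_G(u,v)=o(v)+\min_{b\in\partial R''}\{q(b)+d_G(b,u)\}=o(u)+o(v)+\min_{b\in\partial R''}\{q(b)+d_G(p,b)\}. \]
Maximizing over the vertices $v$ with pattern $q$ gives (iii).
\end{proof}

The leader of $R$ knows all quantities in Lemma~\ref{lem:far}, so it can compute item 5.

Finally, each vertex $u$ lies in the graph of some leaf $R$, whose leader is $u$ or a neighbor of $u$. A leaf has no interior vertices. So if $u$ has pattern $p$ and offset $o(u)$ in $H_R$, then $\ecc(u)=o(u)+\far_R(p)$.

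\paragraph{Round complexity.}
By Lemmas~\ref{lem:region} and~\ref{lem:code}, items 1--5 take $O(D^2)$ words per region. Here $\mu_R$ and $\far_R$ are listed in the lexicographic order of the patterns. Each region carries at most six such messages per pass, along a tree of depth $O(D)$. Thus each depth takes $O(D^2)$ rounds, and the total is $O(D^2\log n)$. All local computation takes polynomial time. This proves Theorem~\ref{thm:upper}.

\section{$\Omega(D^2/\log n)$ round lower bound for planar networks}\label{sec:lower}
As in~\cite{FHW12,ACK16}, we reduce from set disjointness. Our task is to build a planar graph that compares many elements across a small cut.

\paragraph{Construction.}
Let $k,M\ge1$ be integers. The \emph{triangular grid} of side $3k$ has as vertices the triples $x=(x_1,x_2,x_3)$ of nonnegative integers with sum $3k$. Two triples are adjacent if one is obtained from the other by moving one unit between two coordinates. The distance between $x$ and $y$ is $\frac12\|x-y\|_1\le3k$. The $i$th \emph{corner} is the vertex whose $i$th coordinate is $3k$, and its distance from $x$ is $3k-x_i$. Thus different vertices have different patterns with respect to the corners, while their three distances always sum to $6k$.

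The \emph{prism} consists of two copies $A$ and $B$ of this grid, with corresponding corners joined by three \emph{connecting paths} of length $M$. It is planar, since it can be drawn on the surface of a triangular prism. Let $U$ be the set of triples with all coordinates at most $2k$, so $|U|=3k^2+3k+1$. For $x\in U$ let $\bar x=(2k,2k,2k)-x$, which is also in $U$. Put $\Lambda=M+4k$.

\begin{Lem}\label{lem:prism}
For every $x\in U$, the distance in the prism between $x$ in $A$ and $\bar x$ in $B$ is $\Lambda$. All other pairs of vertices are at distance at most $\Lambda-1$.
\end{Lem}
\begin{proof}
Let $x\in A$ and $y\in B$. A simple path between them uses one connecting path or all three. In the second case it passes between two corners in each grid, so its length exceeds $\Lambda$. In the first case the least possible length is
\[ M+6k-\max_i\,(x_i+y_i). \]
The three sums $x_i+y_i$ add up to $6k$. So this length is at most $\Lambda$, with equality exactly when all three sums are $2k$, that is, when $x\in U$ and $y=\bar x$.

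Two vertices of the same grid are at distance at most $3k$. A vertex of a connecting path is within distance $M+3k$ of every grid vertex. Two vertices of connecting paths lie on a common cycle of length $2M+6k$, so they too are within distance $M+3k<\Lambda$.
\end{proof}

\paragraph{Reduction.}
Let $X,Y\subseteq U$. For each $x\in U$ we add two vertices of degree one. The first is attached to $x$ in $A$ if $x\in X$, and to a corner of $A$ otherwise. The second is attached to $\bar x$ in $B$ if $x\in Y$, and to a corner of $B$ otherwise. We reach exactly $n$ vertices by attaching further such vertices to a corner of $A$.

The corners are not in $U$. By Lemma~\ref{lem:prism}, the diameter is $\Lambda+2$ if $X\cap Y\ne\emptyset$, and is $\Lambda$ or $\Lambda+1$ otherwise. Let $V_A$ consist of $A$ and the degree-one vertices attached to it. Exactly three edges leave $V_A$, so Lemma~\ref{lem:sim} gives a lower bound of $\Omega(k^2/\log n)$ rounds.

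\paragraph{Choosing parameters.}
Take $k=\lfloor\min\{D,\sqrt n\}/10\rfloor$ and $M=D-4k-2$. If $c$ is large enough, both are positive, and before padding there are at most $34k^2+3D\le n$ vertices. Since $\Lambda+2=D$, this proves Theorem~\ref{thm:lower}.

\section{$D^{\Theta(h)}$ rounds for $K_h$-minor-free networks}\label{sec:minor}
We first prove Theorem~\ref{thm:minor}(a). We alternate between deleting a few vertices and taking a low diameter partition. Related combinations appear in~\cite{PRS94,CLPP23}. Set
\[ K=3\binom h2,\qquad t=K(\lfloor\log n\rfloor+1),\qquad \gamma=\frac{c_0}{tD}, \]
where $c_0>0$ is a small constant. Let $\ell=O(D\log^2n)$, with $\ell\ge D$, be the depth bound of Lemma~\ref{lem:mpx} for this $\gamma$. Let $\varepsilon=1/(2K^2(2\ell+1))$.

\paragraph{The hierarchy.}
Each \emph{cluster} is a vertex set $C$ with a rooted spanning tree $T_C$ of $G[C]$. The top cluster is $V$, with a BFS tree. The \emph{landmarks} $Z_C$ of $C$ are the vertices whose subtree in $T_C$ has at least $\varepsilon|C|$ vertices. The children of $C$ are the parts obtained by applying Lemma~\ref{lem:mpx} to $G[C\setminus Z_C]$. We do this for $t$ levels. Clusters of one level are disjoint, so they work in parallel.

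With high probability all trees have depth at most $\ell$, and we assume this below. Each depth of $T_C$ contains at most $1/\varepsilon$ landmarks, so $|Z_C|=O(\ell^2)$.

The next proof finds a minor from randomly routed paths. This method is used by Korhonen and Lokshtanov~\cite{KL24} and by Bonnet et al.~\cite{BKLLM26}.

\begin{Lem}\label{lem:halve}
If $C_1,\dots,C_K$ are clusters and each is a child of the preceding one, then $|C_K|\le|C_1|/2$.
\end{Lem}
\begin{proof}
Suppose $|C_K|>|C_1|/2$. Let $F$ be $K_h$ with every edge subdivided twice, and let $e_1,\dots,e_K$ be the edges of $F$. Map the vertices of $F$ independently and uniformly into $C_K$. Let $L_i$ be the path of $T_{C_i}$ between the images of the ends of $e_i$.

Let $i<j$, and suppose that $e_i$ and $e_j$ share no end. Condition on the images of the ends of $e_j$. The path $L_j$ has at most $2\ell+1$ vertices, all in $C_i\setminus Z_{C_i}$. Such a vertex lies on $L_i$ only if an end of $L_i$ falls in its subtree in $T_{C_i}$. That subtree has fewer than $\varepsilon|C_i|<2\varepsilon|C_K|$ vertices. So $L_i$ meets $L_j$ with probability less than $4\varepsilon(2\ell+1)=2/K^2$. There are fewer than $K^2/2$ pairs. Hence, for some map, any two edges of $F$ without a common end have disjoint paths.

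For a vertex $a$ of $K_h$, let $W_a$ be the union of the paths of the edges of $F$ at $a$. These sets are connected and pairwise disjoint. The path of the middle edge between $a$ and $b$ meets $W_a$ and $W_b$. It avoids all other sets $W_{a'}$ and all other middle paths. So $G$ has a $K_h$ minor, a contradiction.
\end{proof}

By Lemma~\ref{lem:halve} and the choice of $t$, a cluster at level $t$ has no children. Thus every cluster is partitioned into its landmarks and its children.

Call a vertex $u$ \emph{protected} if, for every cluster $C$ with $u\in C\setminus Z_C$, the ball of radius $D$ around $u$ in $G[C\setminus Z_C]$ lies in one child. By Lemma~\ref{lem:mpx} and a union bound over the levels, this has probability $1-O(t\gamma D)\ge1/2$.

\begin{Lem}\label{lem:protected}
If $u$ is protected, then every shortest path of $G$ that starts at $u$ lies in some cluster $C$ and meets $Z_C$.
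\end{Lem}
\begin{proof}
Let $C$ be the smallest cluster containing the path. The path has length at most $D$. If it avoided $Z_C$, it would lie in the ball of radius $D$ around $u$ in $G[C\setminus Z_C]$, and hence in a child of $C$.
\end{proof}

\paragraph{Preprocessing.}
We build $O(\log n)$ independent hierarchies. With high probability every vertex is protected in at least one of them. In each cluster $C$ we run a BFS in $G[C]$ from each landmark. The \emph{label} of $u$ lists the triples $(C,z,d_{G[C]}(u,z))$, for all clusters $C\ni u$ of all hierarchies and all $z\in Z_C$. A cluster is named by its hierarchy, its level and its root.

By Lemma~\ref{lem:protected}, $d_G(u,v)$ is the minimum of $d_{G[C]}(u,z)+d_{G[C]}(z,v)$ over the pairs $(C,z)$ that occur in both labels. So two labels determine the exact distance.

Each cluster broadcasts the labels of its landmarks to its vertices. Let $Y_C$ be the set of landmarks of $C$ and of its ancestors, sorted by identifier. It has at most $w=O(t\ell^2)$ elements. Every $u\in C$ now knows its distances to $Y_C$ in $G$, and hence its pattern and offset with respect to $Y_C$ in $G$.

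\paragraph{Computing the eccentricities.}
Fix one hierarchy. For $u\ne v$, let $C$ be the smallest cluster containing both. Let $p,q$ be their patterns and $o(u),o(v)$ their offsets with respect to $Y_C$. Define
\[ \tilde d(u,v)=\min_{z\in Y_C}\{d_G(u,z)+d_G(z,v)\}=o(u)+o(v)+\min_{z\in Y_C}\{p(z)+q(z)\}. \]
Always $\tilde d(u,v)\ge d_G(u,v)$. If $u$ is protected, then equality holds for every $v$, because the cluster given by Lemma~\ref{lem:protected} is $C$ or an ancestor of $C$. Hence $\ecc(u)$ is the minimum, over the hierarchies, of $\max_{v\ne u}\tilde d(u,v)$.

To compute this maximum, color the vertices of each cluster $C$. A landmark gets its own identifier as its color. Any other vertex gets the identifier of the root of its child cluster. Then $C$ is the smallest cluster containing two of its vertices exactly when their colors differ.

For each pattern that occurs in $C$, we collect at the root of $T_C$ the largest offset, a color attaining it, and the largest offset of any other color together with that color. Such records can be merged on the way up the tree. The root broadcasts them. For every pattern $q$, each $u\in C$ then knows the largest offset of a vertex with pattern $q$ and a color different from its own. Doing this in all clusters that contain $u$ gives $\max_{v\ne u}\tilde d(u,v)$.

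\paragraph{Round complexity.}
By Lemma~\ref{lem:lw}, a cluster has $O((wD)^{h-1})$ records, each of $O(w)$ words. Collecting and broadcasting them takes $O(\ell w(wD)^{h-1})$ rounds, even without pipelining. We have $\ell=O(D\log^2n)$ and $w=O(D^2\log^5n)$, and there are $O(\log^2n)$ levels in all hierarchies together. The total is $D^{3h}\log^{O(h)}n$. The preprocessing takes $\tilde O(D^4)$ rounds, which is dominated by this. This proves Theorem~\ref{thm:minor}(a).

\paragraph{The lower bound.}
For Theorem~\ref{thm:minor}(b) we add $a=h-5$ coordinates to the patterns of the prism. We encode them by lengths of paths to a few hubs, a device used in~\cite{AVW16,KPPS25}.

Start with the prism for $M=3hk$, and add $a$ disjoint \emph{hub edges} $s_js'_j$. Let $U^*=U\times\{0,\dots,k\}^a$, and write $|z|=\sum_jz_j$. For each $\omega=(x,z)\in U^*$ add vertices $u_\omega$ and $v_\omega$ and the following paths:
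\begin{itemize}
\item a \emph{stalk} of length $(a+1)k-|z|$ from $u_\omega$ to $x$ in $A$, and a stalk of length $k+|z|$ from $v_\omega$ to $\bar x$ in $B$;
\item for each $j$, a \emph{leg} of length $2hk+z_j$ from $u_\omega$ to $s_j$, and a leg of length $2hk+k-z_j-1$ from $v_\omega$ to $s'_j$.
\end{itemize}
Put $\Lambda^*=(4h+1)k$, which equals $\Lambda+(a+2)k$.

\begin{Lem}\label{lem:apex}
For every $\omega$, the distance between $u_\omega$ and $v_\omega$ is $\Lambda^*$. Any other two vertices of $\{u_\omega,v_\omega:\omega\in U^*\}$ are at distance less than $\Lambda^*$.
\end{Lem}
\begin{proof}
Two of these vertices whose stalks end in the same grid are within distance $2(a+1)k+3k<\Lambda^*$.

Let $\omega=(x,z)$ and $\omega'=(x',z')$. The route from $u_\omega$ to $v_{\omega'}$ over the $j$th hub edge has length $\Lambda^*+z_j-z'_j$. By Lemma~\ref{lem:prism}, the best route through the two stalks and the prism has length at most $\Lambda^*-|z|+|z'|$, with equality exactly when $x=x'$. If none of these routes is shorter than $\Lambda^*$, then $z_j\ge z'_j$ for all $j$ and $|z|\le|z'|$. This forces $z=z'$, and then $x=x'$.

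It remains to show that no simple path from $u_\omega$ to $v_\omega$ is shorter than $\Lambda^*$. Crossing a connecting path costs $3hk$. Entering a hub by one leg and leaving by another, possibly after a hub edge, costs at least $3hk$. A path with two such sections has length at least $6hk>\Lambda^*$. So suppose there is exactly one. If it is a connecting path, the length is at least $\Lambda^*$ by Lemma~\ref{lem:prism}. Otherwise it contains a hub edge. The legs of $u_\omega$ and $v_\omega$ give length $\Lambda^*$. Using a different leg on either side saves at most $k$, but requires a stalk on that side, which costs at least $k$.
\end{proof}

The graph built so far has diameter $O(k)$. Let $\tau$ be its diameter plus two. Given $X,Y\subseteq U^*$, attach a \emph{tail}, a path of length $\tau$, to $u_\omega$ for each $\omega\in X$ and to $v_\omega$ for each $\omega\in Y$. Replace every absent tail by $\tau$ vertices of degree one at a corner of the corresponding grid. Pad to $n$ vertices in the same way.

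Two vertices that do not lie on two different tails are within distance $2\tau$. By Lemma~\ref{lem:apex}, the diameter is $2\tau+\Lambda^*$ if $X\cap Y\ne\emptyset$, and is smaller otherwise. The hub edges and the first edges of the three connecting paths form a cut of $h-2$ edges. Let $V_A$ and $V_B$ be its two sides.

\begin{Lem}
The resulting network is $K_h$-minor-free.
\end{Lem}
\begin{proof}
Suppose it has a $K_h$ model with $i$ branch sets inside $V_A$ and $j$ inside $V_B$. Each remaining branch set contains a cut edge. If $i,j\ge1$, the model needs at least $ij+(h-i-j)\ge h-1$ cut edges, which is too many. So all branch sets meet one of the sides.

Take the graph induced by that side and add a clique on its ends of the cut edges. The branch sets, restricted to that side, form a $K_h$ model in this graph. But deleting its $h-5$ hubs leaves a triangular grid with pendant trees and a triangle on three vertices of the outer face. That graph is planar and so has no $K_5$ minor, a contradiction.
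\end{proof}

Since $|U^*|=\Theta(k^{h-3})$, Lemma~\ref{lem:sim} gives a lower bound of $\Omega(k^{h-3}/\log n)$ rounds. The network has diameter $O(k)$, and has $O(k^{h-2})$ vertices before padding. Taking $k=\lfloor D/c_h\rfloor$ for a large enough constant $c_h$ proves Theorem~\ref{thm:minor}(b).

We close by noting that the exact exponent for $K_h$-minor-free networks is not determined here. Theorem~\ref{thm:minor} places it between $h-3$ and $3h$.

\end{document}
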